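\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:duality}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\title{Reflexponents and Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every orbit of reflecting hyperplanes of a complex reflection group we attach a reflection representation whose dimension is the multiplicity of the corresponding component of the discriminant. This explains why well-generated groups are duality groups, and why an irreducible group of rank $n$ needs at most $n+1$ generating reflections. The classification is not used.
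\end{abstract}

\maketitle

\section{Introduction}

In 1980, Orlik and Solomon compared the exponents and coexponents of the irreducible complex reflection groups. They noticed that the two lists pair off, $e_i+e^*_{n+1-i}=e_n+1$, for exactly those groups of rank $n$ that can be generated by $n$ reflections, and counted this among ``surprising facts for which we have no further explanation''~\cite{OS}. Work of Bessis~\cite{Bes01} and Lehrer--Michel~\cite{LM} later showed uniformly that the pairing forces generation by $n$ reflections. Of the converse, Bessis wrote: ``We still have no good explanation''~\cite[Section 2]{Bes15}. We obtain one from a new theorem on reflexponents.

\subsection{Reflexponents for every orbit}
Let $G$ be a finite complex reflection group acting on an $n$-dimensional space $V$, with reflections $\RR$ and reflecting hyperplanes $\HH$. For $H\in\HH$, let $\alpha_H$ be a linear form defining $H$, and let $o_H$ be the order of its fixer $G_H$. An orbit $\HH_\epsilon\subseteq\HH$, with reflections $\RR_\epsilon$, gives an irreducible factor
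\[\Delta_\epsilon=\prod_{H\in\HH_\epsilon}\alpha_H^{o_H}\]
of the \emph{discriminant} $\Delta=\prod_\epsilon\Delta_\epsilon$. Its \emph{multiplicity} $m_\epsilon$ is its order of vanishing at the origin of $V/G\cong\C^n$. Put $m(G)=\sum_\epsilon m_\epsilon$.

Bessis observed from the classification that $m(G)$ is the least number of reflections generating $G$~\cite[Proposition 4.2]{Bes01}. Williams checked that all generating sets of this size meet $\RR_\epsilon$ equally often. For most orbits he found a representation of that dimension, and named its fake degrees \emph{reflexponents}~\cite{Wil}. Arreche and Williams then constructed such representations uniformly from quotients by normal reflection subgroups~\cite{AW}. Theirs have dimension at most $n$, and for a group with a single orbit they return $V$. Our first result supplies a representation of the right dimension in all cases.

\begin{theorem}\label{thm:main}
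Let $\HH_\epsilon$ be any orbit of reflecting hyperplanes of a finite complex reflection group $G$.
\begin{enumerate}[\rm(1)]
\item There is an irreducible representation $U_\epsilon$ of dimension $m_\epsilon$ on which the elements of $\RR_\epsilon$ act as reflections, with the same determinants as on $V$, and all other reflections act trivially.
\item The number $h_\epsilon=(|\RR_\epsilon|+|\HH_\epsilon|)/m_\epsilon$ is a degree of $G$. The fake degrees $\epsilon_i$ of $U_\epsilon$ and $\epsilon^*_i$ of $U^*_\epsilon$, in increasing order, satisfy
\[\sum_i\epsilon_i=|\RR_\epsilon|,\qquad\sum_i\epsilon^*_i=|\HH_\epsilon|,\qquad\epsilon_i+\epsilon^*_{m_\epsilon+1-i}=h_\epsilon.\]
\item Every set of reflections generating $G$ has at least $m_\epsilon$ elements in $\RR_\epsilon$. Some generating set attains this bound for all orbits at once.
\end{enumerate}
\end{theorem}

\begin{example}
The group $G_{31}$ has rank $4$ and a single class of $60$ reflections, and $m(G_{31})=5$. Here $U_\epsilon$ is the reflection representation of the classical quotient $\mathfrak S_6$. Its fake degrees $4,8,12,16,20$ pair off with sum $24=120/5$, although the exponents and coexponents of $G_{31}$ do not pair off.
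\end{example}

\subsection{Duality in complex reflection groups}
A reflection group is \emph{well-generated} if it can be generated by as many reflections as its rank. Write $d_i=e_i+1$ for the degrees and $d_i^*=e_i^*-1$ for the codegrees.

\begin{theorem}\label{thm:duality}
Let $G$ be irreducible of rank $n$, with largest degree $h$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $G$ is well-generated;
\item $e_i+e^*_{n+1-i}=h$ for all $i$;
\item $m(G)=n$;
\item every parabolic subgroup of rank two is well-generated.
\end{enumerate}
If these fail, then $m(G)=n+1$, so $G$ is generated by $n+1$ reflections. The degrees and codegrees can then be matched so that $n-1$ pairs have sum $h$ and the remaining pair has sum $h+\min_\epsilon h_\epsilon$.
\end{theorem}

\begin{example}
Figure~\ref{fig:bad} lists three groups that are not well-generated. Their exceptional pairs have sums $6+8=8+6$, $6+10=8+8$, and $20+28=24+24$.
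\end{example}

\begin{figure}[htbp]
\[\begin{array}{c|c|c|c|c|c}
G&d_i&d_i^*&m_\epsilon&h_\epsilon&\epsilon_i=\epsilon_i^*\\\hline
G(4,2,3)&4,6,8&4,8,0&1\,;\,3&6\,;\,8&3\,;\,2,4,6\\
G_{12}&6,8&10,0&3&8&2,4,6\\
G_{31}&8,12,20,24&16,12,28,0&5&24&4,8,12,16,20
\end{array}\]
\caption{Codegrees are listed in the order that matches them with the degrees. Semicolons separate orbits.}
\label{fig:bad}
\end{figure}

The equivalence of (i)--(iii) and the bound $n+1$ were known by inspection of the Shephard--Todd list, and the open problem was to prove them without it. As far as we know, Theorem~\ref{thm:main}(1)--(2) has not been stated before in this generality, although its instances can be recognized in that list (compare~\cite{BBR}).

Section~\ref{sec:num} shows that each $\Delta_\epsilon$ is monic of degree $m_\epsilon$ in one basic invariant. In Section~\ref{sec:main}, integrating periods in that direction produces $U_\epsilon$. Section~\ref{sec:duality} deduces Theorem~\ref{thm:duality}.

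\section{Numerology}\label{sec:num}

\subsection{Invariants and vector fields}
Fix an invariant Hermitian form on $V$, and let $\pi_H$ be the orthogonal projection onto $H^\perp$. Write $S=\C[V]$ and $R=S^G=\C[f_1,\dots,f_n]$, with $\deg f_i=d_i$. Let $f\colon V\to Y=\C^n$ be the quotient map. We identify an element of $R$ with its zero set in $Y$.

We use the following classical results, all of which have uniform proofs~\cite{LT,OS,OT,Sol}.
\begin{enumerate}[\rm(a)]
\item The fixer $G_v$ of $v\in V$ is a reflection group, and the germ of $(Y,\Delta)$ at $f(v)$ is that of $G_v$ at the origin. So $\Delta$ has multiplicity $m(G_v)$ at $f(v)$. We write $G_X$ for the fixer of a \emph{flat} $X$, that is, of an intersection of reflecting hyperplanes.
\item The fake degrees of a representation $U$ are the degrees of a homogeneous $R$-basis of $(S\otimes U^*)^G$. If reflections act on $U$ as in Theorem~\ref{thm:main}(1), then bases of $(S\otimes U^*)^G$ and $(S\otimes U)^G$ have determinants $\prod_{\HH_\epsilon}\alpha_H^{o_H-1}$ and $\prod_{\HH_\epsilon}\alpha_H$.
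\item The number of elements with fixed space of codimension two is $\sum_{i<j}e_ie_j$. The sum of their determinants is $\sum_{i<j}e^*_ie^*_j$.
\item The module $T=\mathrm{Der}(R)$ has basis $\partial_i=\partial/\partial f_i$, of degrees $-d_i$. It consists of the invariant rational vector fields on $V$ whose only poles lie along the $H\in\HH$ and have order less than $o_H$. The submodule $D=(S\otimes V)^G$ consists of the fields tangent to $\Delta$. It has a basis of degrees $d_i^*$ and determinant $\Delta$, which is also an $S$-basis of the fields tangent to all $H\in\HH$.
\end{enumerate}
At the image of a general point of $H$ we use the coordinates $\tau=\alpha_H^{o_H}$ and linear coordinates $x$ along $H$. There $D$ has basis $\tau\partial_\tau,\partial_x$.

For the rest of this subsection let $G$ be irreducible, with largest degree $h$. Then $D$ vanishes in negative degrees, and is spanned in degree zero by the Euler field $E$. By Schur's lemma, $\sum_Ho_H\pi_H$ is the scalar
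\[g=\frac{|\RR|+|\HH|}n=\frac1n\sum_i(d_i+d_i^*).\]
Since $|\HH|\le|\RR|$, we have $g<2h$. The next result is deduced in \cite[Section 3]{AEFY} from the case-free theory of quasi-invariants~\cite{BC}.

\begin{theorem}[Abe--Enomoto--Feigin--Yoshinaga]\label{thm:AEFY}
The polynomial vector fields $\theta$ with $\alpha_H^{o_H}\mid\theta(\alpha_H)$ for all $H$ form a free $S$-module generated in degree $g-1$. The $R$-module
\[D_1=\{\theta\in D:\alpha_H^{o_H+1}\mid\theta(\alpha_H)\text{ for all }H\}\]
is free.
\end{theorem}

The first module has rank $n$ and lies in $S\cdot D$, so
\begin{equation}\label{eq:bound}
d_i^*<g<2h.
\end{equation}

For $\kappa\ge0$, the \emph{Dunkl connection}
\[\nabla_\xi\eta=\partial_\xi\eta+\kappa\sum_Ho_H\frac{\alpha_H(\xi)}{\alpha_H}\pi_H\eta\]
is flat, torsion-free and $G$-invariant~\cite[Section 2]{CHL}. Put $w=1+g\kappa$. For homogeneous $\xi$,
\begin{equation}\label{eq:euler}
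\nabla_\xi E=w\xi,\qquad\nabla_E\xi=(w+\deg\xi)\xi.
\end{equation}
Near a general point of $H$, the summand for $H$ is $\kappa\,(d\tau/\tau)\pi_H$, and the others add up to a regular $G_H$-invariant tensor. Counting pole orders gives
\begin{equation}\label{eq:local}
\nabla_TD\subseteq T,\qquad\tau\nabla_{\partial_\tau}\partial_\tau\equiv(\beta-1)\partial_\tau\pmod D,\qquad\text{where }\beta=\frac1{o_H}+\kappa.
\end{equation}

\subsection{The tangent cone of the discriminant}
For duality groups, $\Delta$ is known to be monic in the invariant of top degree~\cite[Theorem 2.4]{Bes15}. The following holds for every reflection group. It is a local relative of the linearity of totally invariant hypersurfaces in projective space~\cite{LuoMeng}, which we do not use.

\begin{proposition}\label{prop:cone}
We have $m(G)<2n$. For each orbit there is a basic invariant $z_\epsilon$, of degree $h_\epsilon$, with the following properties.
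\begin{enumerate}[\rm(1)]
\item At the points of $H\in\HH_\epsilon$ we have $dz_\epsilon+\sum_{d_i<h_\epsilon}p_i\,df_i=0$, for some homogeneous $p_i\in\C[H]$.
\item $\Delta_\epsilon$ is a polynomial in $z_\epsilon$ and invariants of smaller degree. Its term of lowest order is a nonzero multiple of $z_\epsilon^{m_\epsilon}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h$ be the largest degree, and let $K$ denote various constants. Fix $c\in Y$ outside the tangent cone of $\Delta$ at $0$. There is $\delta>0$ such that, for $0<|t|\le\delta$, the ball with center $tc$ and radius $\delta|t|$ misses $\Delta$. On this ball each branch of $f^{-1}$ is bounded by $K|t|^{1/h}$. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
\|(df_v)^{-1}\|\le K|t|^{1/h-1}\qquad\text{whenever }f(v)=tc.
\end{equation}
Since $\Delta$ divides $(\det df)^2$, we also have $|\det df_v|\le K|t|^{m(G)/2}$. Hence $m(G)/2\le n(1-1/h)<n$.

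Let $\omega$ be a limit of unit conormal vectors $\omega_\nu$ to $\Delta$ at points $y_\nu\to0$, each the image of a point lying on exactly one reflecting hyperplane. We claim that $\omega(c)\ne0$. Otherwise choose $c_\nu\to c$ with $\omega_\nu(c_\nu)=0$, and put
\[u_\nu(t)=\frac{\|\omega_\nu\circ df_v\|}{|t|},\qquad\text{where }f(v)=y_\nu+tc_\nu.\]
This does not depend on the choice of $v$. For large $\nu$ it is subharmonic on $|t|\le\delta$ away from finitely many points, and it is continuous for $t\neq0$.

It is also bounded near $t=0$. Indeed, the line is tangent to $\Delta$ there, so $\tau=O(t^2)$. Along the line, $\omega_\nu$ differs from a multiple of $d\tau$ by $O(t)$. The pullback of $d\tau$ to $V$ has size $O(|\tau|^{1-1/o_H})=O(t)$, because $o_H\ge2$.

The maximum principle now gives $u_\nu\le K$, uniformly in $\nu$. In the limit, $\|\omega\circ df_v\|\le K|t|$ when $f(v)=tc$. With \eqref{eq:cauchy} this gives $\|\omega\|\le K|t|^{1/h}$ for all small $t$, which is absurd.

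So every limiting tangent hyperplane lies in the tangent cone, and there are finitely many of them. On $H\in\HH_\epsilon$ write $(\partial_i\Delta_\epsilon)_i$ as a multiple of $(p_i)_i$, with coprime homogeneous $p_i\in\C[H]$. The closure of the graph of $[p]\colon H\dashrightarrow\mathbb P^{n-1}$ has finite fiber over $0$. By Zariski's main theorem $[p]$ is regular at $0$, so some $p_i(0)$ is nonzero. Since $\sum p_i\,df_i=0$ on $H$, the invariant $z_\epsilon=\sum p_i(0)f_i$ satisfies (1), with $\deg z_\epsilon$ in place of $h_\epsilon$.

Take $z_\epsilon$ as a coordinate. The derivative of $\Delta_\epsilon$ in any other coordinate of degree at least $\deg z_\epsilon$ vanishes on $\Delta_\epsilon$, and so is zero. Contracting (1) with $E$ shows that $z_\epsilon(y)=o(\|y\|)$ as $y\to0$ in $\Delta_\epsilon$. The tangent cone of $\Delta_\epsilon$ is therefore $\{z_\epsilon=0\}$. This proves (2), and comparing degrees gives $\deg z_\epsilon=h_\epsilon$.
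\end{proof}

Applied to $G_v$, the proposition shows that the branch of $\Delta$ at $f(v)$ coming from $H\ni v$ has as tangent cone the kernel of $dz_\epsilon+\sum p_i(v)\,df_i$.

\subsection{Horizontal and vertical orbits}
We need the following form of Zariski's theorem (compare \cite[Section 2]{Bes01}).

\begin{fact}\label{fact:zariski}
Write $\Delta=\Delta'\Delta''$. Let $\partial$ be a constant vector field with $\partial\Delta''=0$, lying outside the tangent cone of $\Delta'$ at $f(v)$. A general line parallel to $\partial$ and close to $f(v)$ meets $\Delta'$ in $\mathrm{mult}_{f(v)}\Delta'$ nearby points. The reflections given by loops around these points generate the same subgroup as all the reflections in $G_v$ lying over $\Delta'$.
\end{fact}

\begin{proof}
Work in a small polydisc about $f(v)$. Off a hypersurface in the base, the punctured discs parallel to $\partial$ form a fiber bundle, whose fundamental group maps onto $G_v$. So the loops in one fiber generate a normal subgroup of $G_v$. It contains $G_H$ for one $H$ in each $G_v$-orbit lying over $\Delta'$.
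\end{proof}

Now let $G$ be irreducible. Call an orbit, with its hyperplanes and reflections, \emph{horizontal} if $h_\epsilon=h$ and \emph{vertical} otherwise. Write $\Delta=\Delta_\hor\Delta_\ver$ and $m(G)=m_\hor+m_\ver$ accordingly. Choose the basic invariants so that $z=f_n$ has degree $h$ and $\partial_zz_\epsilon\ne0$ for all horizontal $\epsilon$. Put $R'=\C[f_1,\dots,f_{n-1}]$, with homogeneous maximal ideal $\mm'$ and spectrum $Y'$, and write $\nabla_z=\nabla_{\partial_z}$.

By Proposition~\ref{prop:cone}, $\Delta_\ver$ lies in $R'$, and $\Delta_\hor$ is monic of degree $m_\hor$ in $z$, up to a scalar. Moreover, $\partial_z$ lies outside the tangent cone of $\Delta_\hor$ at every point. Horizontal orbits exist, since otherwise $\partial_z$ would be an element of $D$ of negative degree. Let $N$ be the normal subgroup generated by the horizontal reflections.

\begin{fact}\label{fact:normal}
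\begin{enumerate}[\rm(1)]
\item $m_\hor\ge n$.
\item If the fields tangent to $\Delta_\ver$ have a homogeneous basis, then its degrees are congruent modulo $h$ to the codegrees, in some order.
\item Suppose that all orbits are horizontal. After a linear change of the basic invariants preserving $\partial_z$, the module $D$ has a homogeneous basis with $\theta_n=E/h$ and
\[\theta_i\equiv z^{a_i}\partial_i\pmod{\mm'T},\qquad a_i\in\{1,2\}.\]
The set $I=\{i:a_i=2\}$ has $m(G)-n$ elements, and for every $\kappa\ge0$,
\begin{equation}\label{eq:split}
T=\nabla_zD\oplus\bigoplus_{i\in I}R'\partial_i.
\end{equation}
\end{enumerate}
\end{fact}

\begin{proof}
The group $N$ fixes no nonzero vector, and Fact~\ref{fact:zariski} generates it by $m_\hor$ reflections. This proves (1). In (2), the matrix expressing a basis of $D$ in the given basis has determinant $\Delta_\hor$, which contains $z^{m_\hor}$. Some term in the expansion of this determinant therefore matches the two bases up to powers of $z$.

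For (3), take the graded Smith normal form of $D/\mm'D\subseteq T/\mm'T$ over $\C[z]$. All $a_i$ are positive because the fields in $D$ vanish at $0\in Y$. In particular $E\equiv hz\partial_z$ splits off. Their sum is $m(G)$, and $a_ih=d_i+\deg\theta_i<3h$ by \eqref{eq:bound}.

Finally, \eqref{eq:euler} and \eqref{eq:local} give $hz\nabla_z\theta\equiv(w+\deg\theta)\theta\pmod{\mm'T}$ for homogeneous $\theta\in D$. So $\nabla_z(z^j\theta_i)$ is congruent to a nonzero multiple of $z^{j+a_i-1}\partial_i$. Since $\nabla_z$ is $R'$-linear, \eqref{eq:split} follows from the graded Nakayama lemma.
\end{proof}

\subsection{Parabolic subgroups of rank two}
For irreducible $G$, write $h_H=h_\epsilon$ when $H\in\HH_\epsilon$, and put
\[L(G)=\sum_Ho_H(g-h_H)=ng^2-\sum_\epsilon m_\epsilon h_\epsilon^2.\]
For a list of $n$ numbers, put $\Var(t)=\sum t_i^2-\frac1n(\sum t_i)^2$. Below, $X$ runs over the flats of codimension two with $G_X$ irreducible on $X^\perp$. A superscript $X$ refers to $G_X$.

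\begin{fact}\label{fact:additive}
For each $H$ we have $g-h_H=\sum_{X\subset H}(g^X-h^X_H)$. Each of $L(G)$, $\Var(d)$ and $\Var(d^*)$ is the sum of its values for the groups $G_X$.
\end{fact}

\begin{proof}
A reducible group of rank two has just two hyperplanes, and they are orthogonal. Taking the trace of $\pi_H\sum o_{H'}\pi_{H'}$ therefore gives $g-o_H=\sum_{X\subset H}(g^X-o_H)$.

By Proposition~\ref{prop:cone}(1), the maximal minors of $d(f|_H)$ generate a principal ideal. Its generator is the minor omitting $z_\epsilon$, of degree $|\RR|-h_H+1$. The ideal can be computed locally. Its generator thus vanishes only on the flats $X'\subset H$ of codimension two, to order $|\RR^{X'}|-h_H^{X'}+1$. These orders add up to its degree. Subtracting from
\[|\RR|-o_H+1=\sum_{X'}(|\RR^{X'}|-o_H+1)\]
gives $h_H-o_H=\sum_{X\subset H}(h^X_H-o_H)$, since reducible $G_{X'}$ contribute zero. This proves the first formula and the claim for $L$.

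The operator $\sum(o_H-1)\pi_H$ is the scalar $|\RR|/n$, so
\[\Var(d)=\Var(e)=\sum_{H\ne H'}(o_H-1)(o_{H'}-1)(1-\mathrm{tr}\,\pi_H\pi_{H'})-2\sum_{i<j}e_ie_j.\]
By (c), both terms are sums over flats of codimension two, and they cancel when the fixer is reducible. The same argument, with $1$ in place of $o_H-1$, applies to $d^*$.
\end{proof}

An irreducible group of rank two has $m(G)\in\{2,3\}$ and codegrees $0$ and $2g-d_1-d_2$. Hence $\Var(d^*)-\Var(d)=2(g-d_1)(g-d_2)$. Take $d_1\le d_2$, and list each $h_\epsilon$ with multiplicity $m_\epsilon$. By Fact~\ref{fact:normal}(1), the list is either $(d_2,d_2)$, or $(d_2,d_2,d)$ with $d\in\{d_1,d_2\}$.

In the first case $g=d_2$, and both $L$ and $\Var(d^*)-\Var(d)$ vanish. In the second, $g=d_2+d/2$ and $L=2dd_2-d^2/2>0$, while
\[3\Var(d^*)-3\Var(d)-L=d(d_2+2d-3d_1)\ge0.\]
Summing over $X$, every irreducible group satisfies
\begin{equation}\label{eq:ineq}
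3\Var(d^*)-3\Var(d)\ge L(G).
\end{equation}

\begin{corollary}\label{cor:local}
For any reflection group, $m(G)$ equals the rank of $G$ if and only if $m(G_X)=2$ for every flat of codimension two.
\end{corollary}

\begin{proof}
We may assume that $G$ is irreducible. If $m(G)=n$, then all orbits are horizontal and $g=h$. So $L(G)=0$, which forces every $m(G_X)=2$. Conversely, if every $m(G_X)=2$, then every $h_H=g$ by Fact~\ref{fact:additive}. Then $ng=\sum m_\epsilon h_\epsilon$ gives $m(G)=n$.
\end{proof}

\begin{proposition}\label{prop:three}
A reflection group of rank three has $m(G)\le4$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:cone}, a counterexample is irreducible with $m(G)=5$. Its list of the $h_\epsilon$ has the form $h,h,h,h_1,h_2$. We claim that, with a suitable numbering, the $x_i=h_i-d_i$ are nonnegative and the codegrees are $0,h+x_1,h+x_2$.

If $m_\ver=0$, this is Fact~\ref{fact:normal}(3). Otherwise $\Delta_\ver$ is a reduced weighted homogeneous polynomial in $f_1,f_2$. Its Euler and Hamiltonian fields, together with $\partial_z$, are a basis of the fields tangent to it, by Saito's criterion~\cite{Sai}. By Fact~\ref{fact:normal}(2), two codegrees are divisible by $h$. By \eqref{eq:bound}, they are $0$ and $h$. Number so that $h_2=d_2$ is vertical. The sum of the codegrees then shows that the third is $h+x_1$. Finally $x_1\geq0$: either $h_1=h$, or $\Delta_\ver$ is reduced of multiplicity two and so has degree at least $d_1+d_2$.

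Rescale all these numbers so that $h=1$. Put $u_i=1-h_i\ge0$, $u=u_1+u_2$ and $x=x_1+x_2$. The inequality $|\HH|\le|\RR|$ implies $\sum d_i^*<\sum d_i$, that is, $2x<1-u$. Let $q(a,b)=a^2-ab+b^2$, so that $3\Var(0,a,b)=2q(a,b)$, and put $q_0=q(u_1,u_2)\ge u^2/4$. Then
\begin{align*}
3\Var(d^*)-3\Var(d)&=2q(1+x_1,1+x_2)-2q(u_1+x_1,u_2+x_2)\\
&\le2+2x(1+u)-2q_0<3-u^2-2q_0,
\end{align*}
whereas $L(G)=\frac{10}3-\frac43u-\frac23q_0$. Hence
\[3\Var(d^*)-3\Var(d)-L(G)<-\tfrac13+\tfrac43u-u^2-\tfrac43q_0\le-\tfrac13(1-2u)^2\le0,\]
contradicting \eqref{eq:ineq}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first bound the multiplicity in the absence of vertical orbits.

\begin{proposition}\label{prop:horizontal}
If $G$ is irreducible and all orbits are horizontal, then $m(G)\le n+1$.
\end{proposition}

\begin{proof}
Take $\kappa=0$, so that $\nabla$ is ordinary differentiation on $V$. By \eqref{eq:split}, $M=T/\nabla_zD$ is a free $R'$-module of rank $m(G)-n$, and $\mathrm{Der}(R')\to M$ is onto. Let $M^-$ be the image of $D$ in $M$, and put
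\[Q=M/M^-=T/(D+\nabla_zD).\]
The module $M^-$ vanishes in negative degrees and has dimension at most one in degree zero. It suffices to show that it is free of rank $m(G)-n$, with a basis in degrees at most zero.

\step{Freeness.}
The map $D\to T/D$ induced by $\nabla_z$ is $R$-linear, with cokernel $Q$. To find its kernel, write $\theta(\alpha_H)=\alpha_Hb$ with $b$ invariant under $G_H$. The polar part of $\nabla_z\theta$ along $H$ is that of $b\,\partial_z\alpha_H$, and $\partial_z\alpha_H$ has a pole of order exactly $o_H-1$. So the kernel is $D_1$.

Both $T/D$ and $D/D_1$ are killed by the monic polynomial $\Delta$. They have projective dimension at most one over $R$, using Theorem~\ref{thm:AEFY}. By the Auslander--Buchsbaum formula they are finite free $R'$-modules. Thus $Q$ has projective dimension at most one over $R'$, and $M^-$ is free.

\step{Local generators for $Q$.}
Let $y=f(v)$, where $G_v$ has rank $\rho$. Let $\ell$ be the line through $y$ parallel to $\partial_z$, with parameter $t$. We claim that the stalk $Q_y$ needs at most $m(G_v)-\rho$ generators over $\OO_{Y'}$.

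Let $D_\ell\subseteq T_\ell$ be the completions at $y$ of the restrictions to $\ell$. It suffices to bound the cokernel of $\nabla_z\colon D_\ell\to T_\ell$. Lift $\ell$ to a Puiseux arc at $v$, with monodromy $\sigma\in G_v$. Then $D_\ell$ and $T_\ell$ become lattices in the space of $\sigma$-equivariant $V$-valued Puiseux series, and $\nabla_z$ becomes $d/dt$.

Let $\Lambda$ be the lattice of series of order at least $j$, for a large integer $j$. Then $d/dt\colon\Lambda\to t^{-1}\Lambda$ is bijective, so
\[\dim\mathrm{coker}\,\nabla_z-\dim\ker\nabla_z=\dim T_\ell/t^{-1}\Lambda-\dim D_\ell/\Lambda=m(G_v)-n.\]
The kernel consists of constant vectors in $D_\ell$. These are fixed by $G_v$, so the kernel has dimension at most $n-\rho$. The claim follows.

In particular, $Q_y=0$ when $\rho\le1$. So $Q$ is a torsion $R'$-module, and $M^-$ has rank $m(G)-n$. Since $Q$ has projective dimension at most one, its support in $Y$ has pure codimension two. It is a union of sets $f(X)$ with $G_X$ of rank two and $m(G_X)=3$. By Proposition~\ref{prop:three}, $Q_y$ is cyclic over $\OO_{Y'}$ whenever $\rho\le3$.

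\step{General points of the support.}
At a general point of such an $f(X)$, use as coordinates the basic invariants $u_1,u_2$ of $G_X$ and linear coordinates $x$ along $X$. Then $D$ has a basis $\partial_x,E_X,\theta$, where $E_X$ and $\theta$ are the Euler field and a second basic field of $G_X$. Work in $T$ modulo the $\partial_x$. In this module of rank two, $\nabla_zE_X=\partial_z$, and $\partial_z$ does not vanish. So $\xi\mapsto\xi\wedge\partial_z$ identifies $Q$ with
\[\OO_Y/(E_X\wedge\partial_z,\ \theta\wedge\partial_z,\ \nabla_z\theta\wedge\partial_z).\]

On the smooth hypersurface $E_X\wedge\partial_z=0$ we have $E_X=s\,\partial_z$, where $(s,x)$ are coordinates. There $h^X_\epsilon z^X_\epsilon=s\,\partial_zz^X_\epsilon$ for each orbit of $G_X$, and $\partial_zz_\epsilon^X$ is a unit. So $\theta\wedge E_X$, which is a local equation of $\Delta$, is a unit times $s^3$. Hence $\theta\wedge\partial_z$ is a unit times $s^2$. Since $s\nabla_z\theta=\nabla_{E_X}\theta=(1+\deg\theta)\theta$, the last generator is a unit times $s$.

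Thus $Q$ is the reduced structure sheaf of $f(X)$ at this point, and $T\to Q$ kills $\partial_z$ and the tangent vectors to $f(X)$.

\step{Residues.}
Remove from $Y'$ the images of the flats of codimension at least four, and let $y'$ be a remaining point. The stalk of $Q$ at $y'$ is $\bigoplus_y\OO_{Y'}/(\phi_y)$, where $y$ runs over the points of the support above $y'$. The surjection from $\mathrm{Der}(R')$ onto this stalk is given by one-forms $\omega_y$ that are linearly independent at $y'$.

By the previous step, $\phi_y$ is reduced and $\omega_y$ vanishes on the tangent spaces of $\{\phi_y=0\}$. The kernel of $\omega_y$ then supplies $n-2$ vector fields that are tangent to this hypersurface and independent at $y'$. So the hypersurface is smooth, and we may take $\omega_y=d\phi_y$. Hence the $\phi_y$ are part of a coordinate system, and the kernel of $\mathrm{Der}(R')\to Q$ consists locally of the fields tangent to $\prod\phi_y=0$.

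Take an element of a homogeneous basis of $M^-$, of degree $\delta\ge0$. Extend its coordinate function rationally to $M$, and compose with $\mathrm{Der}(R')\to M$. This gives a nonzero rational one-form $\eta$ on $Y'$, of degree $-\delta$. It is regular on the kernel just described. So near $y'$ it is $\sum c_y\,d\phi_y/\phi_y$ plus a holomorphic form, with holomorphic $c_y$.

Nonzero polynomial one-forms have positive degree, so $\eta$ has a nonzero residue along the image of some $X$. This residue pulls back to a function on $X$ that is holomorphic outside codimension two and homogeneous of degree $-\delta$. By Hartogs' theorem it is holomorphic on $X$. Hence $\delta=0$.
\end{proof}

The next lemma is a form of Katz's middle convolution~\cite{Katz,DR}. Let $\Delta$ be monic of degree $m$ in $z$. The Zariski--van Kampen theorem presents $B=\pi_1(Y\setminus\Delta)$ by meridians $\s_1,\dots,\s_m$ in a general line parallel to $\partial_z$. The relations say that the tuple $(\s_i)$ is fixed by the Hurwitz action of certain braids.

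For an $m\times m$ matrix $C$ with all diagonal entries equal to $1-\zeta$, where $\zeta\ne0$, define operators on the space with basis $v_1,\dots,v_m$ by
\begin{equation}\label{eq:cartan}
\s_iv_j=v_j-C_{ij}v_i.
\end{equation}
For $\lambda\ne0$, let $C^\lambda$ agree with $C$ above the diagonal, with $\lambda C$ below it, and have diagonal entries $1-\lambda\zeta$.

\begin{lemma}\label{lem:katz}
If $C$ defines a representation of $B$ in which no $\s_i$ acts trivially, then every $C^\lambda$ defines a representation of $B$.
\end{lemma}

\begin{proof}
Put $k=i+1$. The Hurwitz move $(\s_i,\s_k)\mapsto(\s_i\s_k\s_i^{-1},\s_i)$ produces a tuple of the form \eqref{eq:cartan} in the basis obtained by setting $v_i'=v_k-C_{ik}v_i$ and $v_k'=v_i$. For $j\ne i,k$, the entries of the new matrix that change are
\begin{align*}
C'_{ik}&=\zeta^{-1}C_{ki},&C'_{ij}&=C_{kj}+\zeta^{-1}C_{ki}C_{ij},&C'_{kj}&=C_{ij},\\
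C'_{ki}&=\zeta C_{ik},&C'_{ji}&=C_{jk}-C_{ik}C_{ji},&C'_{jk}&=C_{ji}.
\end{align*}
So $(C^\lambda)'=(C')^\lambda$, and the change of basis is independent of $\lambda$. Both properties pass to inverse moves, and so to arbitrary braids.

Suppose that a braid fixes the tuple defined by $C$. Since $\s_i-1$ has image $\C v_i$, its change of basis $P$ is diagonal, and $C'=P^{-1}CP$. Then also $(C^\lambda)'=P^{-1}C^\lambda P$, so the braid fixes the tuple defined by $C^\lambda$.
\end{proof}

\begin{thmA}
Every orbit $\HH_\epsilon$ has an irreducible representation $U_\epsilon$ of dimension $m_\epsilon$ on which $\RR_\epsilon$ acts by reflections with unchanged determinants and the other reflections act trivially. Its fake degrees satisfy {\rm(2)}, and generating sets satisfy {\rm(3)}.
\end{thmA}

\begin{proof}
We begin with the construction of $U_\epsilon$.

\step{Reduction to a single orbit.}
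As in \cite{AW}, let $N_\epsilon$ be generated by the reflections outside $\RR_\epsilon$. It contains no element of $\RR_\epsilon$, since it fixes $\prod_{\HH_\epsilon}\alpha_H$. Choose a $G$-stable space of basic invariants of $N_\epsilon$. Then $G/N_\epsilon$ acts linearly on $V/N_\epsilon\cong\C^n$, with invariant ring $R$, and so is a reflection group~\cite{BBR}.

The map $V\to V/N_\epsilon$ is unramified at general points of $H\in\HH_\epsilon$. So $\RR_\epsilon$ acts by reflections with unchanged determinants, and the discriminant of $G/N_\epsilon$ is $\Delta_\epsilon$. After discarding a trivial summand, we may assume that $G$ is irreducible with a single orbit.

If $m(G)=n$, take $U_\epsilon=V$. By Proposition~\ref{prop:horizontal}, the remaining case is $m(G)=n+1$. Then $I=\{j\}$ in Fact~\ref{fact:normal}(3).

\step{Choosing the parameter.}
We have $d_j<h$. Otherwise, by Proposition~\ref{prop:cone}(2), some nonzero constant field would kill $\Delta$ and so lie in $D$. Also $2h-d_j$ is a codegree, and $g=h+h/n$. So \eqref{eq:bound} gives
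\[0<h-d_j<h/n.\]
The multiples of $d_j$ therefore fill more than $n$ residue classes modulo $h$. Choose a large integer $k$ such that $kd_j$ is congruent to no degree modulo $h$. Choose $\kappa$ so that $w=kd_j-h$. For large $k$ we have $\kappa>0$ and $\beta>1$.

The $\nabla$-flat one-forms $\psi$ make up a local system $\mathcal P$ of rank $n$ on $Y\setminus\Delta$. By \eqref{eq:euler}, $d(\psi(E))=w\psi$. A large circle $\mathbf c$ in any line parallel to $\partial_z$ is homotopic to a circle in the $z$-axis. On that axis $E=hz\partial_z$, so $\psi(\partial_i)$ is a multiple of $z^{(w-d_i)/h}$. By the choice of $k$, the loop $\mathbf c$ has no eigenvalue $1$ on $\mathcal P$.

By \eqref{eq:local}, $\nabla$ has a logarithmic pole on $T$ along the smooth part of $\Delta$. Its residue has rank one and nonzero eigenvalue $\beta-1>0$. So every flat form has a limit as $\tau\to0$, and those with limit zero form a line. The local monodromy preserves limits, so it changes a flat form only by an element of this line.

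\step{Integrating periods.}
Let $\Sigma\subset Y'$ be the hypersurface over which $\Delta$ has a multiple root, and put $Y^\circ=Y\setminus(\Delta\cup(\Sigma\times\C))$. In the line through a base point of $Y^\circ$, join the $n+1$ roots $z_i$ to the base point by otherwise disjoint arcs $\gamma_i$, defining meridians $\s_i$. Let $\psi_i\ne0$ be a flat form tending to zero along $\gamma_i$. Then $\s_i\psi_l=\psi_l-C_{il}\psi_i$ for some matrix $C$.

For $\xi\in T$, define germs of functions at the base point by
\[J_i(\xi)=\int_{z_i}^z\psi_i(\xi)\,dz,\qquad J_i=J_i(E).\]
The integrands are bounded near the roots, so $\s_iJ_l=J_l-C_{il}J_i$. Continuing $J_i$ along any loop in $Y^\circ$ gives an integral of the same kind along another path from a root. This is a multiple of the continuation of some $J_l$ along a word in the $\s_i$. So the span $W$ of the $J_i$ is a representation of $\pi_1(Y^\circ)$.

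There is a nontrivial relation $\sum c_i\psi_i=0$. Put $\Pi=\sum c_iJ_i$, viewed as a function of $\xi\in T$. Its values do not depend on $z$. It is $R'$-linear, and it kills $\nabla_zD$ by the fundamental theorem of calculus. So
\[\Pi(\xi)=\mathrm{pr}(\xi)\,\Pi(\partial_j),\]
where $\mathrm{pr}\colon T\to R'$ is the coefficient of $\partial_j$ in \eqref{eq:split}.

We claim that $\Pi(\partial_j)$ is nonzero at the base point. Otherwise, for each $l$, the measure equal to $c_i\psi_i(\partial_l)\,dz$ on $\gamma_i$ has all moments zero. Its Cauchy transform then vanishes on the connected complement of $\bigcup\gamma_i$. So do its jumps across the arcs, which forces every $c_i=0$. It follows that the relation is unique up to scale, and that the $\psi_i$ span $\mathcal P$.

Put $F=\Pi(E)=\phi\,\Pi(\partial_j)$, where $\phi=\mathrm{pr}(E)$. We may differentiate under the integral sign without boundary terms, since $\psi_i$ tends to zero at $z_i$. By \eqref{eq:euler},
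\[dF=w\,\Pi(\partial_j)\,\omega,\qquad\text{where }\omega=\sum_{l<n}\mathrm{pr}(\partial_l)\,df_l.\]
In particular $F\ne0$. Any relation among the $J_i$ differentiates to a relation among the $\psi_i$, so the $J_i$ are linearly independent. Differentiation in $z$ identifies $W/\C F$ with $\mathcal P$.

\step{The function $F$ is a polynomial.}
We have $dF/F=w\,\omega/\phi$, and $F$ is homogeneous of degree $w+h=kd_j$. Contracting with the Euler field gives
\[kd_j\,\phi=w\sum_{l<n}d_lf_l\,\mathrm{pr}(\partial_l).\]
Each $\mathrm{pr}(\partial_l)$ has degree less than $d_j$, and $\mathrm{pr}(\partial_j)=1$. So $\phi$ is a nonzero multiple of $f_j$ plus terms not involving $f_j$, and may be used as a coordinate.

The closed form $dF/F$ has at most a simple pole along $\phi=0$. It therefore differs from a constant multiple of $d\phi/\phi$ by a polynomial form. That form has degree zero, so it vanishes. Comparing degrees, $F$ is a constant times $\phi^k$.

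\step{Descending to $B$.}
The kernel of $\pi_1(Y^\circ)\to B$ is normally generated by meridians $\mathbf b$ of $\Sigma\times\C$. Taking $|z|$ large, we may assume that $\mathbf b$ commutes with a large circle $\mathbf c$. Both loops fix the polynomial $F$. On $W/\C F=\mathcal P$, the loop $\mathbf b$ acts trivially and $\mathbf c-1$ is invertible. Thus $W=\C F+(\mathbf c-1)W$, and
\[(\mathbf b-1)(\mathbf c-1)=(\mathbf c-1)(\mathbf b-1)=0\]
on $W$. So $\mathbf b$ acts trivially, and $W$ is a representation of $B$ of the form \eqref{eq:cartan}.

\step{Descending to $G$.}
The $\s_i$ are conjugate in $B$, because $\Delta$ is irreducible. They have a common determinant $\zeta$ on $W$. None acts trivially, since $\mathbf c$ does not. Apply Lemma~\ref{lem:katz} with $\lambda\zeta$ equal to the determinant of $\s_i$ on $V$.

In the resulting representation $U_\epsilon$, each $\s_i$ is a reflection of order $o_H$. The kernel of $B\to G$ is $\pi_1(V\setminus\bigcup H)$, which is normally generated by $\s_1^{o_H}$. So $U_\epsilon$ is a representation of $G$. Every reflection of $G$ is conjugate to a power of $\s_1$, and so acts as required.

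In any decomposition of $U_\epsilon$ into two summands, $\s_1$ acts trivially on one of them, and hence so does $G$. But $U_\epsilon$ is spanned by the images of the $\s_i-1$, so it has no trivial summand. Thus it is irreducible, and (1) is proved.

\step{Fake degrees and generators.}
We return to an arbitrary $G$. By Proposition~\ref{prop:cone}, $h_\epsilon$ is a degree. The two sums in (2) follow from (b).

Pair homogeneous bases of $(S\otimes U_\epsilon^*)^G$ and $(S\otimes U_\epsilon)^G$. This gives a matrix of size $m_\epsilon$ over $R$, with entries of positive degrees $\epsilon_i+\epsilon_l^*$ and determinant $\Delta_\epsilon$. The coefficient of $z_\epsilon^{m_\epsilon}$ in $\Delta_\epsilon$ is nonzero. It is the determinant of the coefficients of $z_\epsilon$ in the linear parts of the entries. So some permutation matches the $\epsilon_i$ with the $\epsilon_l^*$, with all sums equal to $h_\epsilon$. This proves (2).

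As $s$ runs over a generating set of reflections, the images of $s-1$ span a nonzero submodule of $U_\epsilon$, and hence all of it. So at least $m_\epsilon$ generators lie in $\RR_\epsilon$. Fact~\ref{fact:zariski}, with $v=0$ and $\Delta'=\Delta$, gives a generating set attaining all these bounds.
\end{proof}

\section{Proof of Theorem \ref{thm:duality}}\label{sec:duality}

\begin{thmB}
For $G$ irreducible of rank $n$, conditions {\rm(i)--(iv)} are equivalent. If they fail, then $m(G)=n+1$, and the degrees and codegrees can be matched with $n-1$ sums equal to $h$ and one equal to $h+\min_\epsilon h_\epsilon$.
\end{thmB}

\begin{proof}
By Theorem~\ref{thm:main}(3), any reflection group needs exactly $m(G)$ generating reflections. So (i) is equivalent to (iii), and Corollary~\ref{cor:local} shows that (iii) is equivalent to (iv).

If $m(G)=n$, then all orbits are horizontal and all $a_i=1$ in Fact~\ref{fact:normal}, which gives (ii). Conversely, (ii) gives $nh=\sum m_\epsilon h_\epsilon$. Since $m_\hor\ge n$, this forces $m(G)=n$.

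If all orbits are horizontal, the remaining assertions are Proposition~\ref{prop:horizontal} and Fact~\ref{fact:normal}(3). So suppose that $m_\ver\ge1$. We show that $m_\hor=n$ and $m_\ver=1$.

The reflections in $N$ are exactly the horizontal ones. Let $\mu(v)$ be the multiplicity of $\Delta_\hor$ at $f(v)$, and let $\mu(X)$ be its general value on a flat $X$. By Fact~\ref{fact:zariski}, $N_v$ is generated by $\mu(v)$ reflections.

\step{The horizontal multiplicity.}
Suppose that $m_\hor>n$. The discriminant of $N$ is $\Delta_\hor$, and its multiplicity can only increase when it is written in the invariants of $N$. So $m(N)>n$. By Corollary~\ref{cor:local}, there is a flat $X$ of codimension two with $m(N_X)=3$. Theorem~\ref{thm:main}(3) gives $\mu(X)\ge3$. Since $m(G_X)\le3$, we have $\mu(X)=3$, and no vertical hyperplane contains $X$.

The vertical normals span $V$, so there is a vertical $H$ with $H^\perp\not\subseteq X$. Let $v$ be a general point of $X\cap H$. By Proposition~\ref{prop:three}, $3\le\mu(v)\le m(G_v)-1\le3$.

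Apply Fact~\ref{fact:zariski} to a line passing very close to the image of a general point of $X$ near $v$. The same three loops generate both $N_v$ and $N_X$. So $G_H$ normalizes $N_X$ and preserves $X$. This forces $X\subseteq H$ or $H^\perp\subseteq X$, a contradiction.

\step{The vertical multiplicity.}
Suppose that $m_\ver\ge2$. The vertical hyperplanes form at least two $N$-orbits. Otherwise $G$ would be generated by $N$ and one vertical reflection, contrary to Theorem~\ref{thm:main}(3). If distinct $N$-orbits were always mutually orthogonal, the normals in one of them would span a proper $G$-stable subspace. So there are non-orthogonal vertical hyperplanes $H,H'$ in distinct $N$-orbits. Put $X=H\cap H'$, so that $G_X$ is irreducible of rank two.

The multiplicity of $\Delta_\ver$ along $f(X)$ is at least two. Otherwise $G_X$ would have a single orbit of vertical hyperplanes and be generated by $N_X$ and one vertical reflection. Then $H$ and $H'$ would be conjugate under $N_X$. Moreover $N_X$ is trivial, since a nontrivial normal subgroup of $G_X$ has rank two and would give $m(G_X)\ge4$.

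Choose a horizontal $H''$ whose normal does not lie in $X$, and let $v$ be general in $X\cap H''$. Then $G_v$ is irreducible of rank three. Its nontrivial normal subgroup $N_v$ also has rank three, so $\mu(v)\ge3$. Hence $m(G_v)\ge5$, contradicting Proposition~\ref{prop:three}.

\step{Matching the degrees.}
Now $\Delta_\ver$ can be taken as a basic invariant $f_j$, with $d_j=\min_\epsilon h_\epsilon$. The fields tangent to it have basis $f_j\partial_j$ and the $\partial_i$ for $i\ne j$. By Fact~\ref{fact:normal}(2), the codegrees arise from $0$ and the $h-d_i$, for $i\ne j$, by adding nonnegative multiples of $h$. Since $\sum(d_i+d_i^*)=nh+d_j$, the total added is $h$. The list contains $0$ at least twice, and only one codegree is zero. So the codegrees are $h$ and the $h-d_i$ for $i\ne j$, as required.
\end{proof}

\section{Future Work and Generalizations}

\subsection{Extension of Theorem \ref{thm:main} to infinite quotients of braid groups}
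Lemma~\ref{lem:katz} applies to every $U_\epsilon$, viewed as a representation of $\pi_1(Y\setminus\Delta_\epsilon)$. So for each $\zeta\ne0,1$, the braid group $B$ has a representation of dimension $m_\epsilon$ in which the meridians of $\Delta_\epsilon$ act as pseudo-reflections of determinant $\zeta$, with roots spanning the space. The other meridians act trivially.

Choose integers $k_\epsilon\ge2$, and form the quotient of $B$ in which each meridian of $\Delta_\epsilon$ has trivial $k_\epsilon$-th power. Taking $\zeta=e^{2\pi i/k_\epsilon}$ shows that any set of meridians generating this quotient contains at least $m_\epsilon$ meridians of $\Delta_\epsilon$. This holds whether or not the quotient is finite.

\subsection{A canonical choice of $U_\epsilon$}
The properties in Theorem~\ref{thm:main} do not always determine $U_\epsilon$. For example, $H_3$ has two reflection representations. Our construction also involves a choice of $k$. It would be good to single out one representation uniformly, and to relate it to the flat structures that Kato, Mano and Sekiguchi construct on the orbit spaces of duality groups~\cite{KMS}.

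\subsection{Weighted Poincar\'e series}
Williams also asks for a graded space that realizes his weighted Poincar\'e series and extends it to complex reflection groups~\cite[Section 5.4]{Wil}. We do not address that question. The representations $U_\epsilon$, now available for every orbit, may be useful for it.

\end{document}
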